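\documentclass[10pt,a4paper,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}

\title{Critical Gaussian multiplicative chaos for rough covariances:\\ existence, universality and almost sure convergence}
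\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a Gaussian field with covariance $\log\frac{1}{|x-y|}+L(x,y)$, and let $\mu^\gamma$ be its multiplicative chaos for $\gamma<\gamma_c$. The existing general constructions of the critical chaos $\mu'$ need a decomposition of the field into independent scales, which is available when $L$ is smooth enough. We construct $\mu'$ with no regularity assumption. It suffices that $L$ be measurable and grow at most like $(\log\frac1{|x-y|})^\alpha$ near the diagonal for some $\alpha<1/2$, and the exponent $1/2$ is sharp. The Seneta--Heyde normalization, the derivative normalization and the limit of subcritical measures all yield $\mu'$, whatever the regularization. Euclidean space can be replaced by any compact metric space with an approximately Ahlfors regular measure. When $L$ is bounded, we prove moreover that
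\[
\frac{\mu^\gamma}{\gamma_c-\gamma}\xrightarrow[\gamma\nearrow\gamma_c]{(\textup{a.s.})}2\mu',
\]
at a polynomial rate. Chen and Pain conjectured this almost sure convergence for regular covariances.
\end{abstract}

\section{Introduction}

\subsection{Definitions and motivations}

\paragraph{The model.}
Let $(E,\rho)$ be a compact metric space with open balls $\cB(x,r)$, let $\sigma$ be a finite Borel measure on $E$, and let $d>0$. Set
\[
\gamma_c\coloneqq\sqrt{2d},\qquad \tau(x,y)\coloneqq\log_+\frac1{\rho(x,y)},\qquad \tau_t\coloneqq\tau\wedge t .
\]
We consider a centered Gaussian process $X=(X(g))_{g\in L^2(\sigma)}$ whose covariance is given by a symmetric measurable kernel $K$, that is, $\E[X(g)X(g')]=\iint g(x)K(x,y)g'(y)\,\sigma(\diff x)\sigma(\diff y)$. For $\alpha\in[0,1)$, put
\[
\ell(s)\coloneqq s^\alpha+\log(2+s),\qquad s\geq0.
\]
We say that $(\mathrm H_\alpha)$ holds if there is $C_0>0$ such that, for all $s\geq0$ and all $x\neq y$ in $E$,
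\begin{equation}\label{eq:H}
\abs{\log\sigma(\cB(x,e^{-s}))+ds}\leq C_0\ell(s)
\qquad\text{and}\qquad
\abs{K(x,y)-\tau(x,y)}\leq C_0\ell(\tau(x,y)).
\end{equation}

The main example is a closed cube of $\R^d$ with Lebesgue measure and
\begin{equation}\label{eq:euclid}
K(x,y)=\log\frac1{|x-y|}+L(x,y).
\end{equation}
It satisfies $(\mathrm H_0)$ as soon as $L$ is bounded. Assumption $(\mathrm H_0)$ also covers such kernels on compact Riemannian manifolds, on Ahlfors regular fractals and on boundaries of regular trees. The logarithm in $\ell$ leaves room for random fractals. For instance, $\sigma$ can be the occupation measure of a planar Brownian path on $[0,1]$ independent of the field, with $d=2$, by L\'evy's modulus of continuity and \cite{DPRZ01}.

\paragraph{The subcritical chaos.}
A \emph{regularization} of $X$ is a family $(X_t)_{t\geq1}$ of measurable centered Gaussian fields $(X_t(x))_{x\in E}$, jointly Gaussian with $X$, whose covariances $K_t$ satisfy the following two conditions.
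\begin{itemize}
\item[(R1)] Up to increasing $C_0$, we have $\abs{K_t-\tau_t}\leq C_0\ell(\tau_t)$ on $E\times E$ for all $t\geq1$.
\item[(R2)] As $t\to\infty$, $K_t\to K$ in $\sigma\otimes\sigma$-measure, and $\int gX_t\diff\sigma\to X(g)$ in $L^2(\P)$ for every bounded $g$.
\end{itemize}
Regularizations always exist, see Section~\ref{sec:averages}. For \eqref{eq:euclid} with $L$ bounded on a neighborhood of the cube, they include convolution at scale $e^{-t}$ with any bounded, compactly supported probability density. They also include the usual truncation of a $\star$-scale invariant field. We set
\[
\mu_t^\gamma(\diff x)\coloneqq e^{\gamma X_t(x)-\frac{\gamma^2}2K_t(x,x)}\sigma(\diff x).
\]
For $0\leq\gamma<\gamma_c$, these measures converge to a limit $\mu^\gamma$ which does not depend on the regularization. This is the subcritical \emph{Gaussian multiplicative chaos} (GMC) of Kahane \cite{Kah85}. In our setting the convergence follows from Shamov's approximation theorem \cite{Sha16}, see Proposition~\ref{prop:sub}.

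\paragraph{The critical chaos.}
At $\gamma=\gamma_c$ the limit is zero and a renormalization is needed. For regular kernels on $\R^d$, three renormalizations are known to produce the same non-trivial measure $\mu'$: for any continuous test function $f$, in probability,
\begin{align}
\int f(x)\bigl(\gamma_cK_t(x,x)-X_t(x)\bigr)\mu_t^{\gamma_c}(\diff x)&\xrightarrow[t\to\infty]{}\mu'(f),\label{eq:derivative}\\
\sqrt t\,\mu_t^{\gamma_c}(f)&\xrightarrow[t\to\infty]{}\sqrt{2/\pi}\,\mu'(f),\label{eq:SH}\\
\frac{\mu^\gamma(f)}{\gamma_c-\gamma}&\xrightarrow[\gamma\nearrow\gamma_c]{}2\mu'(f).\label{eq:sublimit}
\end{align}
The proofs start from a field with an exact Markov structure across scales. They reach the kernels \eqref{eq:euclid} through a decomposition theorem of Junnila, Saksman and Webb \cite{JSW19}, which requires $L\in H^s_{\mathrm{loc}}$ for some $s>d$.

\paragraph{Motivations.}
Chen and Pain \cite{CP26} recently showed that the analog of \eqref{eq:sublimit} for branching Brownian motion holds almost surely. They conjectured the same for GMC when the covariance is regular enough \cite[Conjecture~1.12]{CP26}. Behind this restriction lies a more basic question. Subcritical chaos only needs the covariance to be logarithmic up to a bounded error, and it makes sense on metric spaces. Is critical chaos as general, or does it depend on the smoothness of $L$ and on the geometry of $\R^d$? To our knowledge, \eqref{eq:derivative}--\eqref{eq:sublimit} were open even for Lebesgue measure and a general continuous $L$.

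We prove that no regularity is needed, we find the exponent at which perturbations of the covariance start to matter, and we prove the conjecture for every bounded $L$.

\subsection{Main results}

\paragraph{Existence and universality.}
The three constructions are instances of a single convergence. Let $\Phi$ and $\varphi$ be the distribution function and the density of a standard Gaussian variable $N$. For $\epsilon\in\R$ and $t>0$, set
\begin{equation}\label{eq:p}
\fp_t(\epsilon)\coloneqq2\,\E\Bigl[\bigl(\epsilon+N/\sqrt t\bigr)_+\Bigr]=2\epsilon\,\Phi(\epsilon\sqrt t)+\frac{2}{\sqrt t}\varphi(\epsilon\sqrt t).
\end{equation}
Thus $\fp_t(0)=\sqrt{2/(\pi t)}$, and $\fp_t(\epsilon)\to2\epsilon$ as $t\to\infty$ if $\epsilon>0$. Convergence of measures always refers to the weak topology.

\begin{thm}\label{thm:main}
Assume $(\mathrm H_\alpha)$ for some $\alpha<1/2$. There is a random finite measure $\mu'$ on $E$, measurable with respect to $X$, which almost surely has full support and no atoms, such that
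\[
\frac{\mu^\gamma}{\gamma_c-\gamma}\xrightarrow[\gamma\nearrow\gamma_c]{(\P)}2\mu'.
\]
Moreover, for any regularization and any $\gamma_t\to\gamma_c$ with $\gamma_t\leq\gamma_c+t^{-1/2}$,
\begin{equation}\label{eq:window}
\frac{\mu_t^{\gamma_t}}{\fp_t(\gamma_c-\gamma_t)}\xrightarrow[t\to\infty]{(\P)}\mu'.
\end{equation}
\end{thm}

\begin{cor}\label{cor:three}
Assume $(\mathrm H_\alpha)$ for some $\alpha<1/2$. Then \eqref{eq:derivative}, \eqref{eq:SH} and \eqref{eq:sublimit} hold in probability, for any regularization and any continuous $f$.
\end{cor}

The range of $\alpha$ cannot be enlarged.

\begin{prop}\label{prop:sharp}
There is a field satisfying $(\mathrm H_{1/2})$, on an Ahlfors regular space, for which $\mu^\gamma(E)/(\gamma_c-\gamma)\to0$ in probability as $\gamma\nearrow\gamma_c$.
\end{prop}

\paragraph{Almost sure convergence.}
Our second main result says that $\gamma\mapsto\mu^\gamma(f)$, extended by $0$ at $\gamma_c$, is almost surely continuously differentiable up to the critical point. Let $\epsilon_*\coloneqq\min(1/2,\gamma_c/8)$.

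\begin{thm}\label{thm:as}
Assume $(\mathrm H_0)$. The process $(\mu^\gamma)_{\gamma\in[\gamma_c-\epsilon_*,\gamma_c)}$ has a continuous version, and for this version
\[
\frac{\mu^\gamma}{\gamma_c-\gamma}\xrightarrow[\gamma\nearrow\gamma_c]{(\textup{a.s.})}2\mu'.
\]
Moreover, there is a deterministic $c>0$ such that, for each continuous $f$, almost surely, $\gamma\mapsto\mu^\gamma(f)$ is smooth on $[\gamma_c-\epsilon_*,\gamma_c)$ and
\[
\abs{\frac{\mu^\gamma(f)}{\gamma_c-\gamma}-2\mu'(f)}+\abs{\frac{\partial\mu^\gamma(f)}{\partial\gamma}+2\mu'(f)}=O\bigl((\gamma_c-\gamma)^c\bigr)\qquad\text{as }\gamma\nearrow\gamma_c .
\]
\end{thm}

For a kernel \eqref{eq:euclid} on an open subset of $\R^d$ with $L$ locally bounded, we can apply this to countably many closed cubes and obtain almost sure vague convergence. This proves \cite[Conjecture~1.12]{CP26}.

\begin{rem}
Both theorems come from estimates on a single field $X_t$, namely Proposition~\ref{prop:key} and Lemma~\ref{lem:derivatives}, which use (R1) but not (R2). The normalizations in \eqref{eq:window} are therefore asymptotically equivalent even for families of fields whose covariances do not converge.
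\end{rem}

\subsection{Related literature and further questions}

\paragraph{Critical chaos.}
The convergences \eqref{eq:derivative} and \eqref{eq:SH} were first obtained by Duplantier, Rhodes, Sheffield and Vargas \cite{DRSV14a,DRSV14b}, for $\star$-scale invariant fields and the Gaussian free field. Aru, Powell and Sep\'ulveda \cite{APS19} proved \eqref{eq:sublimit} for the free field. For branching random walks, the analogs of \eqref{eq:SH} and \eqref{eq:sublimit} are due to A\"id\'ekon and Shi \cite{AS14} and to Madaule \cite{Mad16}, and the near-critical regime \eqref{eq:window} is studied in \cite{AO13,Mad16,Pai18}.

Junnila and Saksman \cite{JS17} showed that convergence at criticality transfers from one approximation of a field to another, and Powell \cite{Pow18} treated mollifiers in the derivative normalization. The most general existence results that we know are those of \cite{JSW19} and of Lacoin \cite{Lac24}; see \cite{Pow21} for a survey. Rhodes and Vargas \cite{RV15} constructed critical chaos along a planar Brownian path for the free field. The identification \eqref{eq:sublimit} is what carries exact formulas over to the critical point, see \cite{LNPZ26} for a recent use. Derivatives of $\mu^\gamma$ in the subcritical phase are studied in \cite{Jeg26}.

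\paragraph{Gaussian comparison.}
Ding, Roy and Zeitouni \cite{DRZ17} work without a Markov structure. For discrete log-correlated fields whose covariances converge at the microscopic and at the macroscopic scale, they prove convergence in law of the maximum and of the total derivative mass. Ordering two covariances by adding auxiliary Gaussian variables is a classical device, used for example in \cite{Kah85,BZ12,DRZ17}. With a bounded error on the covariance, it usually costs a constant factor. The observation made here is that, for barrier events, the auxiliary variable can be weighted so that the comparison becomes asymptotically exact. Second moment computations under a barrier are standard, and ours follow the pattern of \cite{Ber17,Lac24}.

\paragraph{Further questions.}
The exponent $1/2$ matches the integral test for Brownian motion to stay above a moving boundary \cite{Uch80}. This suggests the following.

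\begin{conj}
Theorem~\ref{thm:main} holds for any concave increasing $\ell$ with $\int_1^\infty\ell(s)s^{-3/2}\diff s<\infty$, and \eqref{eq:sublimit} then holds almost surely.
\end{conj}

We prove almost sure convergence only for $\alpha=0$, and we have not tried to optimize the exponent $c$. Unlike \cite{CP26}, we only consider real parameters.

\subsection{Proof strategy and organization of the paper}

Averaging the field around a point $x$ at the scales $e^{-k}$ gives a Gaussian path indexed by $k$. Its covariance is that of a random walk up to errors $\ell(k)$, but it has no independent increments and may be degenerate. Our main tool, Proposition~\ref{prop:markov}, replaces the Markov property. It says that, when computing the probability that one or two such paths stay above a barrier, everything after time $u$ may be replaced by independent Brownian motions, with a relative error polynomially small in $u$.

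The proof goes from time $u$ to time $2u$ by Slepian's inequality. The covariances to be compared differ by $O(u^\nu)$ for some $\nu<1/2$, and they agree up to time $u$. We order them by adding one Gaussian variable, with a small coefficient $\theta$ up to time $u$ and with coefficient $u^\nu/\theta$ afterwards. The first perturbation is harmless because it is small. The second is harmless because a surviving path is at distance about $\sqrt u$ from the barrier.

We then compute the second moment of the difference of two normalized measures under a barrier. By Proposition~\ref{prop:markov}, the leading term of the two-point function does not depend on the normalization, so it cancels. This happens for each pair of points separately, which is why $K$ needs no continuity.

For the almost sure convergence, \cite{CP26} passes from a pointwise bound to a uniform one with Cauchy's formula. We keep their dyadic decomposition of the parameter. Since no complex chaos is at our disposal, we use instead crude bounds on high derivatives in $\gamma$ and an interpolation inequality.

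Section~\ref{sec:preliminary} contains the barrier estimates. Theorem~\ref{thm:main}, Corollary~\ref{cor:three} and Proposition~\ref{prop:sharp} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:as} in Section~\ref{sec:as}.

\section{Preliminary results}\label{sec:preliminary}

The constants $c,C>0$, and those implied by $O(\cdot)$, depend only on $d,\alpha,C_0$ and $\sigma(E)$. They may change from line to line, and any other dependence is shown by a subscript. In particular they never depend on $t$. In Sections~\ref{sec:averages} and~\ref{sec:sub} we allow any $\alpha<1$.

\subsection{Local averages and the barrier}\label{sec:averages}

For each integer $k\geq1$, fix a maximal $e^{-k}$-separated subset of $E$ and the associated Voronoi partition, with ties broken in a fixed order. Let $Q_k(x)$ be the cell containing $x$. Each cell has diameter at most $2e^{-k}$ and contains a ball of radius $e^{-k}/2$. By \eqref{eq:H}, its measure is at least $e^{-dk-C\ell(k)}$, so there are at most $e^{dk+C\ell(k)}$ cells.

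Fix $t\geq1$ and a field $X_t$ satisfying (R1). Leaving $t$ implicit, we write
\[
Y_k(x)\coloneqq\frac1{\sigma(Q_k(x))}\int_{Q_k(x)}X_t\diff\sigma\quad(1\leq k\leq t),\qquad Y_\infty(x)\coloneqq X_t(x).
\]

\begin{lem}\label{lem:cov}
There is a constant $C_1$ such that, for all $x,y\in E$ and $j,k\in\{1,\dots,\lfloor t\rfloor,\infty\}$,
\[
\abs{\Cov(Y_j(x),Y_k(y))-s}\leq C_1\ell(s),\qquad\text{where }s=\min(j,k,\tau_t(x,y)).
\]
\end{lem}

\begin{proof}
By (R1) and symmetry, we may assume $j\leq k$ and $j<\infty$. The covariance is the mean of $K_t(x',y')$, where $x'$ and $y'$ are sampled independently from $\sigma$ normalized on $Q_j(x)$ and $Q_k(y)$, with $y'=y$ if $k=\infty$. Note that $\abs{\rho(x',y')-\rho(x,y)}\leq4e^{-j}$.

If $\tau(x,y)\leq j-3$, then $s=\tau(x,y)$ and $\abs{\tau(x',y')-s}\leq1$, so (R1) gives the claim. Otherwise $s\in[j-3,j]$ and $\tau_t(x',y')\geq j-4$. For $r\geq0$, the probability that $\tau(x',y')>j+r$ is at most
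\[
\sup_{z\in E}\frac{\sigma(\cB(z,e^{-j-r}))}{\sigma(Q_j(x))}\leq e^{C\ell(j)-dr/2}.
\]
Hence $\abs{\tau_t(x',y')-j}$ has mean $O(\ell(j))$. We conclude by (R1) and the bound $\ell(j+r)\leq\ell(j)+2r$.
\end{proof}

The same computation, with $K$ in place of $K_t$, shows that the averages of $X$ over the cells $Q_{\lfloor t\rfloor}(x)$ satisfy (R1). They also satisfy (R2), because the averaging operators are contractions of $L^2(\sigma)$ which converge to the identity on continuous functions. So regularizations exist.

We now introduce the barrier. Let $A\geq1$ be a parameter, and let $b$ be a constant chosen large enough for the three uses of it in Sections~\ref{sec:averages} and~\ref{sec:sub}. Set
\[
S_k(x)\coloneqq\gamma_ck-Y_k(x)+A+b\,\ell(k),\qquad
G_A\coloneqq\bigl\{S_k(x)\geq2\log(2+k)\ \text{for all }x\in E,\ 1\leq k\leq t\bigr\}.
\]

\begin{lem}\label{lem:GA}
We have $\P(G_A^c)\leq Ce^{-\gamma_cA}$.
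\end{lem}

\begin{proof}
By Chernoff's bound with parameter $\gamma_c$, a given cell of level $k$ violates the condition with probability at most $\exp(-dk-\gamma_cA-(\gamma_cb-C)\ell(k))$. We sum over the cells and over $k$, with $b$ large.
\end{proof}

For a sequence $z=(z_k)$ and $u\geq1$, define
\[
\Psi_u(z)\coloneqq\psi\Bigl(\min_{1\leq k\leq u}z_k\Bigr),\qquad\text{where }\psi(r)\coloneqq(r+1)_+\wedge1 .
\]
This function is nondecreasing and $1$-Lipschitz for the sup norm, and it vanishes if some $z_k\leq-1$ with $k\leq u$. We write $\Psi(x)\coloneqq\Psi_t(S(x))$. On $G_A$ we have $\Psi\equiv1$.

Let $e^k_\gamma(x)\coloneqq\exp(\gamma Y_k(x)-\frac{\gamma^2}2\Var Y_k(x))$ and $e_\gamma\coloneqq e_\gamma^\infty$. We denote by $\P^x_\gamma$ the probability measure with density $e_\gamma(x)$, and by $\P^{x,y}_{\gamma_1,\gamma_2}$ the one with density $e^{-\gamma_1\gamma_2K_t(x,y)}e_{\gamma_1}(x)e_{\gamma_2}(y)$. Recall that tilting by $e^\xi$, for $\xi$ in the Gaussian space, adds $\Cov(\xi,\cdot)$ to the means and leaves the covariances unchanged. We always write
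\[
\gamma=\gamma_c-\epsilon,\qquad\gamma_i=\gamma_c-\epsilon_i .
\]
By Lemma~\ref{lem:cov}, for $0\leq\gamma\leq\gamma_c$,
\begin{equation}\label{eq:mean}
\E^x_\gamma[S_k(x)]\geq\epsilon k+A+(b-\gamma_cC_1)\ell(k).
\end{equation}
Finally, let $n(x,y)\coloneqq\max(1,\lfloor\tau_t(x,y)\rfloor)$. By \eqref{eq:H},
\begin{equation}\label{eq:pairs}
\sigma\otimes\sigma\bigl(n(x,y)=n\bigr)\leq e^{-dn+C\ell(n)}.
\end{equation}

\begin{lem}\label{lem:two}
Let $\gamma_1,\gamma_2\in[\gamma_c/2,2\gamma_c]$ and $\beta\coloneqq\gamma_1+\gamma_2-\gamma_c$. For $x,y\in E$, $n=n(x,y)$ and $k\in\{n,\dots,\lfloor t\rfloor,\infty\}$,
\[
\E\Bigl[e^k_{\gamma_1}(x)\,e^k_{\gamma_2}(y)\,e^{\beta S_n(x)}\Bigr]\leq C_A\exp\Bigl(dn-\frac{\epsilon_1^2+\epsilon_2^2}2\,n+C\ell(n)\Bigr).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cov}, the logarithm of the left-hand side is
\[
\bigl(\gamma_1\gamma_2+\beta\gamma_c+\beta^2/2-\beta(\gamma_1+\gamma_2)\bigr)n+\beta A+O(\ell(n)).
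\]
The coefficient of $n$ equals $\gamma_1\gamma_2-\beta^2/2=d-(\epsilon_1^2+\epsilon_2^2)/2$.
\end{proof}

\subsection{The subcritical measures}\label{sec:sub}

We use the following uniqueness and approximation results of Shamov \cite{Sha16}. Let $X$ and a sequence of measurable fields $X_{t_j}$ belong to a separable Gaussian space $\cH$. For $\xi\in\cH$, let $h_\xi\in L^2(\sigma)$ be defined by $\int gh_\xi\diff\sigma=\Cov(X(g),\xi)$. Assume that
\begin{itemize}
\item[(i)] $K_{t_j}\to K$ in measure, and $\Cov(X_{t_j}(\cdot),\xi)\to h_\xi$ in measure for every $\xi\in\cH$;
\item[(ii)] the variables $\mu^\gamma_{t_j}(E)$ are uniformly integrable.
\end{itemize}
Then $\mu^\gamma_{t_j}(f)\to\mu^\gamma(f)$ in $L^1$ for every bounded measurable $f$. Here $\mu^\gamma$ is the unique $\cH$-measurable random measure with mean $\sigma$ which, for each $\xi\in\cH$, is multiplied by $e^{\gamma h_\xi}$ under the Cameron--Martin shift by $\xi$.

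\begin{prop}\label{prop:sub}
Let $0\leq\gamma<\gamma_c$. Conditions \textup{(i)} and \textup{(ii)} hold for any regularization and any $t_j\to\infty$. The measure $\mu^\gamma$ is a function of $X$ and does not depend on the regularization. If $\gamma>\gamma_c/2$, then $\max_{Q\in\mathcal Q}\mu^\gamma(Q)\to0$ in probability as the mesh of the finite partition $\mathcal Q$ tends to $0$.
\end{prop}

\begin{proof}
Consider the operators $J_tg=\int gX_t\diff\sigma$ and $Jg=X(g)$ on $L^2(\sigma)$. By (R1), (R2) and dominated convergence, $K_t\to K$ in $L^2(\sigma\otimes\sigma)$. So $J_t^*J_t$ converges in norm to the compact operator $J^*J$. Since $J_t\to J$ strongly, it follows that $\|J_t-J\|\to0$. Hence $J_t^*\xi\to J^*\xi=h_\xi$ in $L^2(\sigma)$, which gives (i).

If $\gamma\leq\gamma_c/2$, then $\gamma^2<d$ and $\mu_t^\gamma(E)$ is bounded in $L^2$ by \eqref{eq:pairs}. Let $\gamma>\gamma_c/2$. Since $\Psi(x)\leq e^{\beta(S_n(x)+1)}$, Lemma~\ref{lem:two} and \eqref{eq:pairs} give, for all $k\geq1$,
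\begin{equation}\label{eq:L2sub}
\E\iint_{n(x,y)\geq k}\Psi(x)\Psi(y)\,\mu_t^\gamma(\diff x)\mu_t^\gamma(\diff y)\leq C_A\sum_{n\geq k}e^{-\epsilon^2n+C\ell(n)}<\infty .
\end{equation}
By \eqref{eq:mean} with $b\geq\gamma_cC_1$ and Chernoff's bound with parameter $\epsilon$,
\[
\E[\mu_t^\gamma(1-\Psi)]\leq\sigma(E)\sup_x\sum_k\P^x_\gamma(S_k(x)<0)\leq C_\epsilon e^{-\epsilon A}.
\]
These two bounds prove (ii). The cell averages of $X$ form a regularization which belongs to $\cH$ and is a function of $X$, so the second claim follows from uniqueness. The last claim follows from \eqref{eq:L2sub} and Lemma~\ref{lem:GA}, by letting $t$, then $k$, then $A$ tend to infinity.
\end{proof}

Slepian's inequality \cite{Sle62} states that if two centered Gaussian vectors have the same variances, then the one with larger covariances gives a larger probability to each orthant $\{z_a\leq r_a\ \forall a\}$, and by symmetry to each orthant $\{z_a\geq r_a\ \forall a\}$. It yields the lower bound that will show that $\mu'\neq0$.

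\begin{lem}\label{lem:lower}
If $K_t\geq0$ on $E\times E$, then $\E^x_\gamma[\Psi(x)]\geq\frac12(1-e^{-2\epsilon})$ for all $x\in E$ and $0<\epsilon\leq\gamma_c$.
\end{lem}

\begin{proof}
Let $h(k)\coloneqq(k-C_1\ell(k))_+$, which is nondecreasing by concavity of $\ell$. By Lemma~\ref{lem:cov} and the assumption, $\Cov(Y_j(x),Y_k(x))\geq h(j\wedge k)$. Let $B$ be a Brownian motion and let $\eta_k$ be independent centered Gaussian variables with variances $\Var Y_k(x)-h(k)\in[0,2C_1\ell(k)]$. For $C_2$ large, we have $\eta_k\leq C_2\ell(k)$ for all $k$ with probability at least $1/2$. Take $b\geq\gamma_cC_1+C_2$. By \eqref{eq:mean} and Slepian's inequality,
\[
\P^x_\gamma\bigl(S_k(x)\geq0\ \forall k\bigr)\geq\P\bigl(B_{h(k)}+\eta_k\leq\epsilon k+1+C_2\ell(k)\ \forall k\bigr)\geq\tfrac12\,\P\bigl(B_s\leq1+\epsilon s\ \forall s\geq0\bigr).
\]
The last probability equals $1-e^{-2\epsilon}$.
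\end{proof}

\subsection{Barrier estimates for almost Brownian paths}\label{sec:barrier}

From now on $\alpha<1/2$. We fix
\[
\nu\coloneqq\frac\alpha2+\frac14\in\Bigl(\alpha,\frac12\Bigr),\qquad\omega\coloneqq\frac12-\nu,\qquad\delta\coloneqq\frac{\omega^2}{100}.
\]
For a standard Brownian motion $B$, let $q_\epsilon(a,s)\coloneqq\P(a+B_r+\epsilon r\geq0\ \forall r\in[0,s])$. For $s>0$, this vanishes if $a\leq0$, and for $a\geq0$ it equals
\[
\Phi\Bigl(\frac{\epsilon s+a}{\sqrt s}\Bigr)-e^{-2\epsilon a}\Phi\Bigl(\frac{\epsilon s-a}{\sqrt s}\Bigr).
\]
The subtracted term is at most $1$. Differentiating twice in $a$, we get
\begin{equation}\label{eq:q}
0\leq\partial_aq_\epsilon(a,s)\leq2\bigl(|\epsilon|+s^{-1/2}\bigr),\qquad
\abs{q_\epsilon(a,s)-a_+\fp_s(\epsilon)}\leq C\bigl(\epsilon^2+s^{-1}\bigr)a^2 .
\end{equation}

Call $F\colon\R^n\to[0,\infty)$ an \emph{orthant mixture} if $F(z)$ is a constant multiple of $\P(z_a\geq r_a\ \forall a)$ for some random vector $r$ in $[-\infty,\infty)^n$. Such functions are nondecreasing, and their class is stable under products and translations. It contains $\Psi_u$ and $z\mapsto q_\epsilon(z_u,s)$.

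\begin{lem}\label{lem:slepian}
Let $Z,\widetilde Z$ be Gaussian vectors in $\R^n$ and let $w\in(0,\infty)^n$ be such that, for all $a,a'$,
\[
\bigl|\E Z_a-\E\widetilde Z_a\bigr|\leq w_a,\qquad\bigl|\Cov(Z_a,Z_{a'})-\Cov(\widetilde Z_a,\widetilde Z_{a'})\bigr|\leq w_aw_{a'}.
\]
Let $\Lambda,D\geq1$ be such that $n$, $w_a$ and $\E[Z_a^2]$ are at most $\Lambda^D$. Then, for any orthant mixture $F$ with $F(z)\leq\Lambda^D(1+\|z\|_\infty)^2$,
\[
\E F(\widetilde Z-3\Lambda w)-C_De^{-\Lambda}\leq\E F(Z)\leq\E F(\widetilde Z+3\Lambda w)+C_De^{-\Lambda}.
\]
\end{lem}

\begin{proof}
Let $N$ be a standard Gaussian variable, and let $\eta_a$ be centered Gaussian variables with variances $w_a^2+\Var\widetilde Z_a-\Var Z_a\in[0,2w_a^2]$, all independent of each other and of $Z,\widetilde Z$. The vectors $Z+\eta$ and $\widetilde Z+Nw$ have the same variances, and the second has larger covariances. By Slepian's inequality and the assumption on the means,
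\[
\E F(Z+\eta+\Lambda w)\leq\E F\bigl(\widetilde Z+(N+\Lambda+1)w\bigr).
\]
Outside an event of probability at most $(n+1)e^{-\Lambda^2/4}$, we have $N\leq\Lambda$ and $\eta_a\geq-\Lambda w_a$ for all $a$. By the Cauchy--Schwarz inequality, this event contributes at most $C_De^{-\Lambda}$ to the expectations involved. This proves the upper bound. The lower bound follows by exchanging the roles of $Z$ and $\widetilde Z$.
\end{proof}

Let $p\in\{1,2\}$, let $T$ be a positive integer and let $R\geq1$. We say that a Gaussian family $(Z^i_k)_{1\leq i\leq p,\,1\leq k\leq T}$ is \emph{$R$-almost Brownian with drifts $\epsilon_i$} if $|\epsilon_i|\leq T^{\delta-1/2}$ and
\begin{equation}\label{eq:almost}
\bigl|\E Z^i_k-\epsilon_ik\bigr|\leq Rk^\nu,\qquad
\bigl|\Cov(Z^i_j,Z^{i'}_k)-\1_{i=i'}(j\wedge k)\bigr|\leq R(j\wedge k)^\nu .
\end{equation}
For such a family and an integer $v\leq T$, let
\[
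\pi_v\coloneqq\P\bigl(Z^i_k\geq-2\ \text{for all }i\leq p,\ k\leq v\bigr).
\]
We start with a rough bound.

\begin{lem}\label{lem:rough}
If $R\leq v^\delta$, then $\pi_v\leq Cv^{-p/2+\omega/6}$.
\end{lem}

\begin{proof}
We may assume that $v$ is large. Apply Lemma~\ref{lem:slepian} with $\Lambda=v^\delta$, $w_k=Rk^\nu$ and $\widetilde Z^i_k=B^i_k+\epsilon_ik$, where the $B^i$ are independent Brownian motions. We get
\[
\pi_v\leq\prod_i\P\bigl(B_k+\epsilon_ik\geq-5v^{2\delta}k^\nu\ \forall k\leq v\bigr)+Ce^{-v^\delta}.
\]
The bridges of $B$ between consecutive integers are independent of $(B_k)$, and with probability at least $1/2$ the first $v$ of them stay above $-v^{2\delta}$. Let $g(s)\coloneqq(1+s)^{\nu+\omega/2}-1$. Distinguishing whether or not $6v^{2\delta}\leq(1+s)^{\omega/2}$, we see that $6v^{2\delta}(1+s)^\nu\leq a+g(s)$ with $a=Cv^{2\delta/\omega}$. So the $i$-th factor is at most
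\[
2\,\P\bigl(a+g(s)+B_s+\epsilon_is\geq0\ \forall s\in[0,v]\bigr).
\]
Since $\int_0^\infty g'(s)^2\diff s<\infty$, Girsanov's theorem, H\"older's inequality and \eqref{eq:q} bound this by
\[
Cq_{\epsilon_i}(a,v)^{1-\delta}\leq C(av^{\delta-1/2})^{1-\delta}\leq Cv^{-1/2+\omega/12}.\qedhere
\]
\end{proof}

The next result is our substitute for the Markov property at time $u$.

\begin{prop}\label{prop:markov}
Let $Z$ be $R$-almost Brownian with drifts $\epsilon_i$, and set $\lambda_i\coloneqq|\epsilon_i|+T^{-1/2}$. Let $u\leq T/2$ be an integer, larger than some constant, with $R\leq u^\delta$. Then
\[
\abs{\E\prod_i\Psi_T(Z^i)-\E\prod_i\Psi_u(Z^i)\,q_{\epsilon_i}(Z^i_u,T-u)}
\leq C\Bigl(u^{-\omega/6}\,\Pi+e^{-u^\delta}\Bigr)\prod_i\lambda_i,
\]
where $\Pi\coloneqq\max_{u\leq v\leq T}v^{p/2-\omega/6}\pi_v$.
\end{prop}

By Lemma~\ref{lem:rough}, $\Pi\leq C$. We keep $\Pi$ in the statement because it is much smaller in the two-point computation.

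\begin{proof}
For $v\leq T/2$ let $F^i_v(z)\coloneqq\Psi_v(z)q_{\epsilon_i}(z_v,T-v)/\lambda_i$, and let $F^i_T\coloneqq\Psi_T/\lambda_i$. Set $V_v\coloneqq\E\prod_iF^i_v(Z^i)$. We go from $u$ to $T$ through the times $2^ju$ that are at most $T/2$. It is enough to show that, if $v<v'\leq4v$ are two consecutive times of this sequence, then
\begin{equation}\label{eq:onestep}
\abs{V_{v'}-V_v}\leq Cv^{p/2-\omega/3}\pi_v+Ce^{-v^\delta}.
\end{equation}

\underline{Comparison with a Brownian continuation.}
Let $B^i$ be independent Brownian motions, independent of $Z$. Define $\widetilde Z^i_k\coloneqq Z^i_k$ for $k\leq v$, and
\[
\widetilde Z^i_k\coloneqq Z^i_v+B^i_{k-v}+\epsilon_i(k-v)\qquad\text{for }v<k\leq v'.
\]
The means and covariances of $Z$ and $\widetilde Z$ agree when all time indices are at most $v$. In all other cases they differ by at most $3v^{\delta+\nu}$, by \eqref{eq:almost}. So Lemma~\ref{lem:slepian} applies with
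\[
w_k=v^{-\omega/2}\quad(k\leq v),\qquad w_k=3v^{\delta+1/2-\omega/2}\quad(v<k\leq v'),\qquad\Lambda=v^\delta,
\]
and $F=\prod_iF^i_{v'}$. The growth condition on $F$ holds by \eqref{eq:q} if $v'\leq T/2$, and because $F\leq T\leq4v$ if $v'=T$. We obtain
\begin{equation}\label{eq:sandwich}
\E F(\widetilde Z-3\Lambda w)-Ce^{-v^\delta}\leq V_{v'}\leq\E F(\widetilde Z+3\Lambda w)+Ce^{-v^\delta}.
\end{equation}
Let $\theta\coloneqq v^{3\delta-\omega/2}$. For $v$ large, $3\Lambda w_k\leq\theta$ if $k\leq v$, and $3\Lambda w_k\leq\theta\sqrt v$ if $k>v$.

\underline{Integrating the continuation.}
Write $\bar q_i(a)\coloneqq q_{\epsilon_i}(a,T-v)/\lambda_i$ and
\[
U^\pm\coloneqq\prod_i\Psi_v(Z^i\pm\theta)\,\bar q_i\bigl(Z^i_v\pm3\theta\sqrt v\bigr).
\]
We have
\[
\Psi_v(z)\,\1_{\{z_k\geq0\ \forall k\in(v,v']\}}\leq\Psi_{v'}(z)\leq\Psi_v(z)\,\1_{\{z_k\geq-1\ \forall k\in(v,v']\}}.
\]
If $v'<T$, the factor $q_{\epsilon_i}(\cdot,T-v')$ in $F^i_{v'}$ is the conditional probability that the shifted continuation stays nonnegative at all real times between $v'$ and $T$. It follows that $\E[F(\widetilde Z-3\Lambda w)\mid Z]\geq U^-$.

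In the other direction, on $[v,v']$ we must pass from integer times to real times. The bridges of the $B^i$ on the corresponding unit intervals are independent of everything else, and they all stay above $-\theta\sqrt v$ with probability at least $1-6ve^{-2\theta^2v}\geq1-\theta$. Hence $(1-\theta)\,\E[F(\widetilde Z+3\Lambda w)\mid Z]\leq U^+$.

By \eqref{eq:sandwich}, $V_{v'}$ therefore lies between $\E U^-$ and $(1-\theta)^{-1}\E U^+$, up to $Ce^{-v^\delta}$. So does $V_v$, by monotonicity.

\underline{Conclusion.}
By \eqref{eq:q}, $\bar q_i$ is $C$-Lipschitz and vanishes at $0$. Both $U^+$ and $U^-$ vanish outside the event defining $\pi_v$. If $|Z^i_v|\leq v^{1/2+2\delta}$ for all $i$, then
\[
(1-\theta)^{-1}U^+-U^-\leq C\theta v^{p/2+4\delta}\leq Cv^{p/2-\omega/3}.
\]
The complementary event has probability at most $Ce^{-cv^{4\delta}}$, so it contributes at most $Ce^{-v^\delta}$ by the Cauchy--Schwarz inequality. This proves \eqref{eq:onestep}.
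\end{proof}

\section{Existence and universality: proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix a measurable function $f$ with $|f|\leq1$. For $\epsilon\geq-t^{-1/2}$, set
\[
M_\epsilon\coloneqq\frac{\mu_t^{\gamma_c-\epsilon}(f\Psi)}{\fp_t(\epsilon)}.
\]
By \eqref{eq:p}, in this range $\fp_t(\epsilon)$ is bounded above and below by constant multiples of $\epsilon\vee t^{-1/2}$. The following estimate is the core of the paper.

\begin{prop}\label{prop:key}
There is $c_0>0$ such that, if $t^{-1/2}\leq\lambda\leq\epsilon_*$ and $\epsilon,\epsilon'\in[-t^{-1/2},\lambda]$, then
\[
\E\abs{M_\epsilon-M_{\epsilon'}}\leq C_A\,r(\lambda),\qquad\text{where }
r(\lambda)\coloneqq\begin{cases}\lambda^{c_0}&\text{if }\alpha=0,\\(\log\frac1\lambda)^{-c_0}&\text{if }0<\alpha<1/2.\end{cases}
\]
\end{prop}

\begin{proof}
\underline{Reduction and choice of scales.}
It is enough to prove the bound when $\epsilon$ and $\epsilon'$ belong to
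\[
I_\lambda\coloneqq\bigl\{\epsilon\geq-t^{-1/2}:\ \lambda^{1+\delta}\leq\epsilon\vee t^{-1/2}\leq\lambda\bigr\}.
\]
Indeed, any $\epsilon\in[-t^{-1/2},\lambda]$ is linked to $\lambda$ by such steps through the points $\lambda^{(1+\delta)^j}$, and $\sum_{j\geq0}r(\lambda^{(1+\delta)^j})\leq Cr(\lambda)$. Since $\E|M_\epsilon|\leq C\lambda^{-1-\delta}$ on $I_\lambda$, we may also assume that $\lambda$ is small, depending on $A$.

Let
\[
T\coloneqq\lfloor t\wedge\lambda^{-2-3\delta}\rfloor,\qquad u\coloneqq\lfloor\lambda^{-1/2}\rfloor .
\]
For $\epsilon\in I_\lambda$ we have $|\epsilon|\leq\lambda\leq T^{\delta-1/2}$ and $|\epsilon|+T^{-1/2}\leq C\fp_t(\epsilon)$. We need one more scale $m$. If $\alpha=0$, let $m\coloneqq\lceil\lambda^{-\kappa}\rceil$, where $\kappa\in(0,\delta/4)$ is chosen at the end. If $\alpha>0$, let $m\coloneqq\lceil(\log\frac1\lambda)^\kappa\rceil$ for some fixed $\kappa\in(1/\nu,1/\alpha)$. In both cases,
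\begin{equation}\label{eq:m}
m\leq\lambda^{-\delta/4}\qquad\text{and}\qquad m^\nu/\log(1/\lambda)\xrightarrow[\lambda\to0]{}\infty .
\end{equation}

We raise the barrier after time $m$. Set
\[
\widehat S_k(x)\coloneqq S_k(x)-k^\nu\1_{k>m},\qquad\widehat\Psi(x)\coloneqq\Psi_t(\widehat S(x))\leq\Psi(x),
\]
and define $\widehat M_\epsilon$ like $M_\epsilon$, with $\widehat\Psi$ in place of $\Psi$. By Lemma~\ref{lem:cov}, for parameters in $I_\lambda$, the bounds \eqref{eq:almost} hold for all times up to $t$ in the following two situations.
\begin{itemize}
\item[(a)] The path $S(x)$, or the path $\widehat S(x)$, under $\P^x_\gamma$, with drift $\epsilon$ and $R=C_A$.
\item[(b)] The pair $(\widehat S(x),\widehat S(y))$ under $\P^{x,y}_{\gamma_1,\gamma_2}$ when $n(x,y)\leq m$, with drifts $\epsilon_1,\epsilon_2$ and $R=C_Am$.
\end{itemize}

In both situations, times after $T$ are negligible. There are such times only if $t>\lambda^{-2-3\delta}$, and then the drifts are at least $\lambda^{1+\delta}$. At a time $k>T$, each path then has mean at least $\lambda^{1+\delta}k/2$ and variance at most $2k$. So replacing $\Psi_t$ by $\Psi_T$ changes the expectations below by at most
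\begin{equation}\label{eq:tail}
2\sum_{k>T}e^{-\lambda^{2+2\delta}k/16}\leq C\lambda^3e^{-\lambda^{-\delta/2}} .
\end{equation}
Note that $\lambda^3\leq C\fp_t(\epsilon_1)\fp_t(\epsilon_2)$ for $\epsilon_1,\epsilon_2\in I_\lambda$.

\underline{Cost of raising the barrier.}
Apply Proposition~\ref{prop:markov} at time $m$, with $p=1$, to each of the two paths in (a). They coincide up to time $m$, so the main terms are equal. Moreover $\Pi\leq C$ by Lemma~\ref{lem:rough}. Together with \eqref{eq:tail}, this gives
\begin{equation}\label{eq:raise}
\E\bigl|M_\epsilon-\widehat M_\epsilon\bigr|\leq\frac1{\fp_t(\epsilon)}\int\E^x_\gamma\bigl[\Psi(x)-\widehat\Psi(x)\bigr]\sigma(\diff x)\leq C_A\,m^{-\omega/6}.
\end{equation}

It remains to bound a second moment. For $\epsilon_1,\epsilon_2\in I_\lambda$, let
\[
\Gamma_{x,y}(\epsilon_1,\epsilon_2)\coloneqq\frac{\E\bigl[e_{\gamma_1}(x)e_{\gamma_2}(y)\widehat\Psi(x)\widehat\Psi(y)\bigr]}{\fp_t(\epsilon_1)\fp_t(\epsilon_2)} .
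\]
Then
\begin{equation}\label{eq:second}
\E\bigl[(\widehat M_\epsilon-\widehat M_{\epsilon'})^2\bigr]\leq\iint\bigl|\Gamma_{x,y}(\epsilon,\epsilon)-\Gamma_{x,y}(\epsilon,\epsilon')-\Gamma_{x,y}(\epsilon',\epsilon)+\Gamma_{x,y}(\epsilon',\epsilon')\bigr|\,\sigma(\diff x)\sigma(\diff y).
\end{equation}
Below, $n=n(x,y)$ and $\beta=\gamma_1+\gamma_2-\gamma_c\geq\gamma_c/2$.

\underline{Close pairs.}
If $n>m$, then $\widehat\Psi(x)\leq e^{\beta(S_n(x)-n^\nu+1)}$. By Lemma~\ref{lem:two}, \eqref{eq:pairs} and \eqref{eq:m}, these pairs contribute to \eqref{eq:second} at most
\begin{equation}\label{eq:close}
C_A\lambda^{-3}\sum_{n>m}e^{C\ell(n)-\gamma_cn^\nu/2}\leq C_A\lambda .
\end{equation}

\underline{Distant pairs.}
Let $n\leq m$, and let $Z=(Z^1,Z^2)$ be the pair in (b). We first bound the corresponding quantity $\Pi$. For $u\leq v\leq T$, the event defining $\pi_v$ forces $e^{\beta(S_n(x)+2)}\geq1$. Hence
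\[
e^{\gamma_1\gamma_2K_t(x,y)}\,\pi_v\leq\E\bigl[e_{\gamma_1}(x)e_{\gamma_2}(y)e^{\beta(S_n(x)+2)}\bigr]\,\pi_v^*,
\]
where $\pi_v^*$ is the probability of the same event after a further tilt by $e^{\beta S_n(x)}$. This tilt moves the means by $O(m)$, so \eqref{eq:almost} still holds with $R=C_Am\leq u^\delta$. Lemmas~\ref{lem:two} and~\ref{lem:rough} give
\begin{equation}\label{eq:Pi}
e^{\gamma_1\gamma_2K_t(x,y)}\,\Pi\leq C_Ae^{dn+C\ell(n)}.
\end{equation}
Set
\[
\mathcal E_n\coloneqq u^{-\omega/6}e^{dn+C\ell(n)}+e^{Cm-u^\delta}.
\]
By Proposition~\ref{prop:markov}, \eqref{eq:tail} and \eqref{eq:Pi}, $\Gamma_{x,y}(\epsilon_1,\epsilon_2)$ is within $C_A\mathcal E_n$ of
\begin{equation}\label{eq:mainterm}
e^{\gamma_1\gamma_2K_t(x,y)}\,\E^{x,y}_{\gamma_1,\gamma_2}\Bigl[\prod_{i=1,2}\Psi_u(Z^i)\frac{q_{\epsilon_i}(Z^i_u,T-u)}{\fp_t(\epsilon_i)}\Bigr].
\end{equation}

We now compare \eqref{eq:mainterm} with
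\[
H(x,y)\coloneqq e^{\gamma_c^2K_t(x,y)}\,\E^{x,y}_{\gamma_c,\gamma_c}\Bigl[\Psi_u(\widehat S(x))\,\Psi_u(\widehat S(y))\,\widehat S_u(x)_+\,\widehat S_u(y)_+\Bigr],
\]
which does not depend on $\epsilon_1,\epsilon_2$. There are three differences.
\begin{itemize}
\item The ratio of the prefactors is $1+O(\lambda m)$.
\item The two tilts give the same covariances, and up to time $u$ their means differ by $O(\lambda u)=O(\lambda^{1/2})$.
\item We have $\abs{q_{\epsilon_i}(a,T-u)/\fp_t(\epsilon_i)-a_+}\leq C\lambda(1+a^2)$. This follows from \eqref{eq:q} and from $\fp_{T-u}(\epsilon_i)=(1+O(\lambda))\fp_t(\epsilon_i)$. To check the latter, use $\partial_s\fp_s(\epsilon)=-s^{-3/2}\varphi(\epsilon\sqrt s)$. If $T=\lfloor t\rfloor$, the relative error is $O(u/t)$. Otherwise $\epsilon_i\geq\lambda^{1+\delta}$ and it is $O(e^{-c\lambda^{-\delta}})$.
\end{itemize}
Realize the paths in $H(x,y)$ as a deterministic shift of $Z$. Both integrands then vanish outside the event defining $\pi_u$. When $|Z^1_u|,|Z^2_u|\leq u^{1/2+2\delta}$, they differ by at most $Cu^{1/2+2\delta}e^{\gamma_1\gamma_2K_t(x,y)}$, prefactors included. The complementary event contributes at most $Ce^{Cm-u^\delta}$ by the Cauchy--Schwarz inequality. Since $u^{1/2+2\delta}\pi_u\leq u^{-\omega/6}\Pi$, we conclude from \eqref{eq:Pi} that
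\[
\abs{\Gamma_{x,y}(\epsilon_1,\epsilon_2)-H(x,y)}\leq C_A\mathcal E_n\qquad\text{for all }\epsilon_1,\epsilon_2\in I_\lambda .
\]
The term $H(x,y)$ cancels in \eqref{eq:second}. By \eqref{eq:pairs} and \eqref{eq:m}, distant pairs therefore contribute at most $C_A\lambda^{\omega/12}e^{C\ell(m)}$, where $C$ does not depend on $\kappa$.

\underline{Conclusion.}
Combining this with \eqref{eq:raise} and \eqref{eq:close}, we get
\[
\E\abs{M_\epsilon-M_{\epsilon'}}\leq C_A\bigl(m^{-\omega/6}+\lambda^{\omega/24}e^{C\ell(m)}\bigr).
\]
If $\alpha=0$, then $e^{C\ell(m)}\leq C\lambda^{-C\kappa}$ and we take $\kappa$ small. If $\alpha>0$, then $\ell(m)=o(\log\frac1\lambda)$ because $\kappa\alpha<1$. In both cases the right-hand side is at most $C_Ar(\lambda)$ for some $c_0>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\underline{Convergence.}
Since $\Psi\equiv1$ on $G_A$, Proposition~\ref{prop:key} and Lemma~\ref{lem:GA} give, for $\eta>0$, $t^{-1/2}\leq\lambda\leq\epsilon_*$ and $\epsilon\in[-t^{-1/2},\lambda]$,
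\begin{equation}\label{eq:cauchy}
\P\left(\abs{\frac{\mu_t^{\gamma_c-\epsilon}(f)}{\fp_t(\epsilon)}-\frac{\mu_t^{\gamma_c-\lambda}(f)}{\fp_t(\lambda)}}>\eta\right)\leq Ce^{-\gamma_cA}+\frac{C_Ar(\lambda)}\eta .
\end{equation}
This bound is uniform over measurable $f$ with $|f|\leq1$, and it vanishes as $\lambda\to0$ and then $A\to\infty$. Letting $t\to\infty$ with $\epsilon>0$ fixed, we see that $\mu^{\gamma_c-\epsilon}(f)/(2\epsilon)$ is Cauchy in probability as $\epsilon\searrow0$. Since $E$ is compact, the measures $\mu^{\gamma_c-\epsilon}/(2\epsilon)$ converge in probability to a finite measure $\mu'$, which is a function of $X$. To get \eqref{eq:window}, take $\epsilon=\gamma_c-\gamma_t$ in \eqref{eq:cauchy}, and let $t\to\infty$, then $\lambda\to0$, then $A\to\infty$.

\underline{Full support.}
Let $f$ be continuous with $0\leq f\leq1$ and $f\not\equiv0$. Adding an independent Gaussian constant to $X$ and to all the $X_t$ preserves the assumptions and multiplies $\mu'$ by a positive factor. So we may assume that $K_t\geq0$ for all $t$. Take $A=1$. By Lemma~\ref{lem:lower}, there is $a>0$ such that $\E M_\lambda\geq a$ whenever $t^{-1/2}\leq\lambda\leq\epsilon_*$. Fix $\lambda$ so that $\E|M_0-M_\lambda|\leq a/4$ for all $t\geq\lambda^{-2}$. Then $M_0\wedge M_\lambda$ has mean at least $3a/4$, and by \eqref{eq:L2sub} its second moment is bounded uniformly in $t$. By the Paley--Zygmund inequality, $\P(M_0\geq a/2)$ is bounded away from $0$. Since $M_0\leq\mu_t^{\gamma_c}(f)/\fp_t(0)$, we get $\P(\mu'(f)>0)>0$.

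If $\xi=X(g)$ with $g$ bounded, then $h_\xi=\int K(\cdot,y)g(y)\sigma(\diff y)$ is bounded. The shift by $\xi$ multiplies each $\mu^\gamma$ by $e^{\gamma h_\xi}$, so it leaves the event $\{\mu'(f)>0\}$ invariant up to a null set. These $\xi$ form a dense subspace of the Gaussian space of $X$. By the zero-one law for Cameron--Martin shifts \cite[Section~2.5]{Bog98}, the event has probability $1$. Using countably many $f$, we conclude that $\mu'$ has full support almost surely.

\underline{Absence of atoms.}
For each center, all but countably many spheres are almost surely $\mu'$-null. So there are finite partitions $\mathcal Q$ of arbitrarily small mesh whose cells have almost surely $\mu'$-null boundaries. Let $\eta>0$, choose $A$ and $\lambda$ so that the right-hand side of \eqref{eq:cauchy} is at most $\eta$, and set $\Delta\coloneqq\mu'-\mu^{\gamma_c-\lambda}/(2\lambda)$. Letting $t\to\infty$ and then $\epsilon\searrow0$ in \eqref{eq:cauchy}, we get, for any choice of signs $s_Q$,
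\[
\P\Bigl(\Bigl|\sum_{Q\in\mathcal Q}s_Q\Delta(Q)\Bigr|>\eta\Bigr)\leq\eta .
\]
With independent uniform signs, the absolute value of the sum is at least $\max_Q|\Delta(Q)|$ with conditional probability at least $1/2$. Hence $\P(\max_Q|\Delta(Q)|>\eta)\leq2\eta$. Let the mesh tend to $0$ and use the last claim of Proposition~\ref{prop:sub}. We find that $\mu'$ has an atom of mass larger than $2\eta$ with probability at most $2\eta$. As $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
Only \eqref{eq:derivative} remains, and we may assume $f\geq0$. The function
\[
\phi_t(w)\coloneqq\sqrt t\int f(x)\exp\Bigl(\frac w{\sqrt t}\bigl(\gamma_cK_t(x,x)-X_t(x)\bigr)\Bigr)\mu_t^{\gamma_c}(\diff x)
\]
is convex, and $\phi_t'(0)$ is the left-hand side of \eqref{eq:derivative}. Since $K_t(x,x)/t\to1$ uniformly, \eqref{eq:window} gives, for $|w|\leq1$,
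\[
\phi_t(w)=\bigl(e^{w^2/2}+o(1)\bigr)\sqrt t\,\mu_t^{\gamma_c-w/\sqrt t}(f)\xrightarrow[t\to\infty]{(\P)}e^{w^2/2}\,\fp_1(w)\,\mu'(f).
\]
By convexity, $\phi_t'(0)$ lies between the difference quotients of $\phi_t$ on either side of $0$. It therefore converges in probability to $\fp_1'(0)\mu'(f)=\mu'(f)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $E=\{0,1\}^{\mathbb N}$ with the uniform measure and $\rho=e^{-\tau}$, where $\tau(x,y)$ is the length of the common prefix of $x$ and $y$. This space is Ahlfors regular with $d=\log2$. Let $v(s)\coloneqq s+\sqrt s$ and $K\coloneqq v(\tau)$. Running independent time-changed Brownian motions along the edges of the binary tree, we obtain a regularization $(X_s)$, defined for all $s\geq0$, with covariances $v(s\wedge\tau)$.

The process $\mu_s^{\gamma_c}(E)$ is a nonnegative continuous martingale, so it is almost surely bounded. It dominates $2^{-\lceil s\rceil}e^{\gamma_cX_s(x)-dv(s)}$ for each $x$. Since $\sqrt{v(s)}\leq\sqrt s+1/2$, the events
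\[
G'_A\coloneqq\Bigl\{X_s(x)\leq A+\gamma_cv(s)-\tfrac{\gamma_c}2\sqrt{v(s)}\ \text{for all }x\in E,\ s\geq0\Bigr\}
\]
have probability tending to $1$ as $A\to\infty$. By Fatou's lemma and Girsanov's theorem,
\[
\E\bigl[\mu^\gamma(E)\1_{G'_A}\bigr]\leq\P\bigl(A+B_v+\epsilon v\geq\tfrac{\gamma_c}2\sqrt v\ \ \forall v\geq0\bigr).
\]
Apply the Markov property at a fixed time $V$, together with $q_\epsilon(a,\infty)\leq2\epsilon a$ for $a\geq0$. This gives
\[
\limsup_{\epsilon\searrow0}\frac{\E[\mu^\gamma(E)\1_{G'_A}]}{2\epsilon}\leq\E\Bigl[(A+B_V)\1_{\{A+B_v\geq\frac{\gamma_c}2\sqrt v\ \forall v\leq V\}}\Bigr]=A\,\P\bigl(\mathcal R_v\geq\tfrac{\gamma_c}2\sqrt v\ \forall v\leq V\bigr),
\]
where $\mathcal R$ is a three-dimensional Bessel process started from $A$. Since $\liminf_{v\to\infty}\mathcal R_v/\sqrt v=0$ almost surely, the right-hand side tends to $0$ as $V\to\infty$.
\end{proof}

\section{Almost sure convergence: proof of Theorem~\ref{thm:as}}\label{sec:as}

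In this section $\alpha=0$, so that $e^{C\ell(k)}\leq Ck^C$. Proposition~\ref{prop:key} gives a polynomial rate for each value of $\gamma$, and we need to make it uniform in $\gamma$. For this we use a smooth barrier. Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $|f|\leq1$, set
\[
\chi_k(x)\coloneqq\chi\Bigl(\sum_{i=1}^ke^{-S_i(x)}\Bigr),\qquad\widetilde M(\gamma)\coloneqq\mu_t^\gamma\bigl(f\chi_{\lfloor t\rfloor}\bigr).
\]
On $G_A$ the sum is less than $1$, so $\widetilde M(\gamma)=\mu_t^\gamma(f)$ for all $\gamma$. The next bound is crude. What matters is that each derivative costs only a factor $1/\lambda$.

\begin{lem}\label{lem:derivatives}
There is a constant $C_3$ such that, for all integers $j\geq0$, all $\lambda\leq\epsilon_*$ and all $\epsilon\in[\lambda/2,\lambda]$,
\[
\E\Bigl[\bigl|\widetilde M^{(j)}(\gamma_c-\epsilon)\bigr|^2\Bigr]\leq C_{A,j}\,\lambda^{-2j-2C_3}.
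\]
\end{lem}

\begin{proof}
\underline{Decomposition over scales.}
Fix $x,y$ and let $n=n(x,y)$. Write $\chi_{\lfloor t\rfloor}(x)\chi_{\lfloor t\rfloor}(y)=\sum_{k=n}^{\lfloor t\rfloor}\Xi_k$, where
\[
\Xi_n\coloneqq\chi_n(x)\chi_n(y),\qquad\Xi_k\coloneqq\chi_k(x)\chi_k(y)-\chi_{k-1}(x)\chi_{k-1}(y)\quad(k>n).
\]
Set $F_k(\gamma_1,\gamma_2)\coloneqq\E[e_{\gamma_1}(x)e_{\gamma_2}(y)\Xi_k]$. Then
\begin{equation}\label{eq:dersum}
\E\Bigl[\bigl|\widetilde M^{(j)}(\gamma)\bigr|^2\Bigr]\leq\iint\sum_{k=n}^{\lfloor t\rfloor}\bigl|\partial_1^j\partial_2^jF_k(\gamma,\gamma)\bigr|\,\sigma(\diff x)\sigma(\diff y).
\end{equation}

We view $\Xi_k$ as a smooth function of the vector $\mathbf S=(S_i(x),S_i(y))_{i\leq k}$. Let $\eta\coloneqq\lambda/4$, $W_n\coloneqq1$, and $W_k\coloneqq e^{-\eta S_k(x)}+e^{-\eta S_k(y)}$ for $k>n$. We claim that any derivative of $\Xi_k$ of order $l\geq0$, in directions of sup norm at most $1$, is bounded by
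\begin{equation}\label{eq:Xi}
C_l\,e^{\beta S_n(x)}\,W_k\qquad\text{for every }\beta\in[0,\gamma_c].
\end{equation}
Indeed, every such derivative of a sum $\Sigma=\sum_ie^{-S_i}$ is bounded by $\Sigma$. Next, $\chi$ and its derivatives vanish on $[2,\infty)$, so only configurations with $S_n(x)\geq-1$ contribute. Finally, with $z=e^{-S_k}$, the identity $\chi(\Sigma+z)-\chi(\Sigma)=z\int_0^1\chi'(\Sigma+sz)\diff s$, used when $z\leq1$, provides a factor $\min(1,z)\leq z^\eta$.

\underline{Removing the scales finer than $k$.}
We tilt by $\gamma_1(Y_\infty-Y_k)(x)+\gamma_2(Y_\infty-Y_k)(y)$ and find
\[
F_k(\gamma_1,\gamma_2)=\E\Bigl[e^k_{\gamma_1}(x)\,e^k_{\gamma_2}(y)\;e^{\gamma_1\gamma_2\zeta}\,\Xi_k(\mathbf S+\gamma_1\mathbf r_1+\gamma_2\mathbf r_2)\Bigr].
\]
Here $\zeta\coloneqq K_t(x,y)-\Cov(Y_k(x),Y_k(y))$, and $\mathbf r_1,\mathbf r_2$ are the vectors of covariances of $\mathbf S$ with $(Y_\infty-Y_k)(x)$ and $(Y_\infty-Y_k)(y)$. By Lemma~\ref{lem:cov}, $|\zeta|$, $\|\mathbf r_1\|_\infty$ and $\|\mathbf r_2\|_\infty$ are $O(\ell(k))$. By \eqref{eq:Xi}, a derivative of order $l$ in $(\gamma_1,\gamma_2)$ of the product of the last two factors is at most $C_l\,\ell(k)^lk^Ce^{\beta S_n(x)}W_k$.

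Let $h\coloneqq\min(\eta,k^{-1/2})$, so that $h^2\Var Y_k\leq C$ and $\ell(k)\leq C/h$. Cauchy's estimate on a circle of radius $h$, for the entire function $\gamma\mapsto e^k_\gamma$, gives
\[
|\partial_\gamma^le^k_\gamma|\leq C_lh^{-l}\bigl(e^k_{\gamma-h}+e^k_{\gamma+h}\bigr).
\]
By Leibniz's rule,
\begin{equation}\label{eq:leibniz}
\bigl|\partial_1^j\partial_2^jF_k(\gamma,\gamma)\bigr|\leq C_j\,h^{-2j}k^C\max_{\gamma_1,\gamma_2\in\{\gamma-h,\gamma+h\}}\E\Bigl[e^k_{\gamma_1}(x)\,e^k_{\gamma_2}(y)\,e^{\beta S_n(x)}\,W_k\Bigr],
\end{equation}
where in each term we choose $\beta=\gamma_1+\gamma_2-\gamma_c$.

\underline{Summation.}
In \eqref{eq:leibniz} we have $\epsilon_1,\epsilon_2\geq\eta$. By Lemma~\ref{lem:two}, the expectation without $W_k$ is at most $C_An^Ce^{dn-\eta^2n}$. Under the corresponding tilt, Lemma~\ref{lem:cov} shows that $S_k(x)$ and $S_k(y)$ have variance $k+O(\ell(k))$, and that their means are $\epsilon_i(k-n)+A+O(\ell(k))$ with $i=1$ and $i=2$ respectively. So, for $k>n$, the mean of $W_k$ under this tilt is at most $Ck^Ce^{-\eta^2(k-n)+\eta^2k/2}$. For all $k\geq n$ we obtain
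\[
\bigl|\partial_1^j\partial_2^jF_k(\gamma,\gamma)\bigr|\leq C_{A,j}\,(\lambda^{-2}+k)^j\,k^C\,e^{dn-\lambda^2k/32}.
\]
By \eqref{eq:pairs}, the right-hand side of \eqref{eq:dersum} is then at most $C_{A,j}\sum_{k\geq1}(\lambda^{-2}+k)^jk^Ce^{-\lambda^2k/32}$. Since $C$ does not depend on $j$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:as}]
Let $f$ be continuous with $|f|\leq1$.

\underline{The smooth version.}
Let $J$ be a compact subinterval of $[\gamma_c-\epsilon_*,\gamma_c)$. By Lemmas~\ref{lem:derivatives} and~\ref{lem:GA}, the norms of the functions $\gamma\mapsto\mu_t^\gamma(f)$ in each Sobolev space $H^j(J)$ form a tight family. These functions converge pointwise in probability, so by compactness of the Sobolev embeddings they converge in probability in each $C^j(J)$. The limit is a smooth version of $\gamma\mapsto\mu^\gamma(f)$. Doing this for a countable dense family of functions $f$, containing the constant $1$, we obtain a continuous version of $\gamma\mapsto\mu^\gamma$. For any continuous $f$, the process $\mu^\gamma(f)$ given by this version is indistinguishable from the smooth one.

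\underline{The uniform estimate.}
For $\epsilon\in(0,\epsilon_*]$, let
\[
g_t(\epsilon)\coloneqq\mu_t^{\gamma_c-\epsilon}(f)-\frac{\fp_t(\epsilon)}{\fp_t(0)}\,\mu_t^{\gamma_c}(f),\qquad g(\epsilon)\coloneqq\mu^{\gamma_c-\epsilon}(f)-2\epsilon\mu'(f).
\]
We have $\fp_t'(\epsilon)=2\Phi(\epsilon\sqrt t)$, and so $|\fp_t^{(j)}(\epsilon)|\leq C_j\epsilon^{1-j}$ for $j\geq1$. By the first step and Theorem~\ref{thm:main}, $g_t\to g$ in probability in $C^1$ on compact subintervals of $(0,\epsilon_*]$.

Let $I=[\lambda/2,\lambda]$ with $t^{-1/2}\leq\lambda\leq\epsilon_*$. On $G_A$,
\[
g_t(\epsilon)=\fp_t(\epsilon)(M_\epsilon-M_0)=\widetilde M(\gamma_c-\epsilon)-\fp_t(\epsilon)M_0 .
\]
Also $\E|M_0|\leq\E|M_{\epsilon_*}|+C_A\leq C_A$. Proposition~\ref{prop:key} and Lemma~\ref{lem:derivatives} therefore give, for $\epsilon\in I$ and $j\geq1$,
\begin{equation}\label{eq:twobounds}
\E\bigl[\1_{G_A}|g_t(\epsilon)|\bigr]\leq C_A\lambda^{1+c_0},\qquad\E\bigl[\1_{G_A}|g_t^{(j)}(\epsilon)|\bigr]\leq C_{A,j}\lambda^{-j-C_3}.
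\end{equation}

Cut $I$ into $\lceil\lambda^{-c_0/4}\rceil$ intervals of equal length $h$, so that $h$ is of order $\lambda^{1+c_0/4}$. For $j\geq2$, the $C^1$ norm of a function on $[0,1]$ is bounded by a constant times the sum of the $L^1$ norms of the function and of its $j$-th derivative. Rescaling this inequality to each piece, we get
\[
\sup_I\bigl(|g_t|+h|g_t'|\bigr)\leq C_j\Bigl(h^{-1}\int_I|g_t|+h^{j-1}\int_I|g_t^{(j)}|\Bigr).
\]
By \eqref{eq:twobounds}, the expectation of the right-hand side on $G_A$ is at most $C_{A,j}(\lambda^{1+3c_0/4}+\lambda^{(j-1)c_0/4-C_3})$. We fix $j$ so large that the first term dominates. Then
\begin{equation}\label{eq:block}
\E\Bigl[\1_{G_A}\sup_{\epsilon\in I}\Bigl(\frac{|g_t(\epsilon)|}\epsilon+|g_t'(\epsilon)|\Bigr)\Bigr]\leq C_A\lambda^{c_0/2}.
\end{equation}

\underline{Conclusion.}
Fix $\epsilon_0>0$. Multiply \eqref{eq:block} by $\lambda^{-c_0/4}$ and sum over the values $\lambda=2^{-i}\epsilon_*$ that are at least $\epsilon_0$. Apply Markov's inequality and Lemma~\ref{lem:GA}, and let $t\to\infty$ and then $\epsilon_0\to0$. We obtain, for all $z>0$,
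\[
\P\left(\sup_{0<\epsilon\leq\epsilon_*}\epsilon^{-c_0/4}\Bigl(\frac{|g(\epsilon)|}\epsilon+|g'(\epsilon)|\Bigr)>z\right)\leq Ce^{-\gamma_cA}+\frac{C_A}z .
\]
Letting $z\to\infty$ and then $A\to\infty$ shows that the supremum is almost surely finite. This is the quantitative statement of the theorem, with $c=c_0/4$. Applying it to the countable dense family of test functions gives the almost sure convergence of the measures.
\end{proof}

\end{document}
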